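\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Hs}{\nabla\bar\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}

\title{The Ricci potential and convergence of the Calabi flow on K-semistable Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
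On a K-semistable Fano manifold, we prove that the weak Calabi flow starting from any smooth metric in the anticanonical class is smooth after a finite time. It converges in the Gromov--Hausdorff topology to the possibly singular K\"ahler--Einstein metric on the K-polystable degeneration. This confirms Donaldson's conjectural picture for these classes, including the case where singularities form at infinite time. We assume neither global existence nor a curvature bound. The proof uses a new monotonicity formula and parabolic estimates which depend only on the Ricci potential.
\end{abstract}

\tableofcontents

\section{Introduction}

To find canonical metrics in a K\"ahler class, E. Calabi \cite{Cal} proposed the flow
\begin{equation}\label{CF}
\frac{\partial\vp}{\partial t}=S(\omega_\vp)-\underline S,\qquad \omega_\vp=\omega_0+\ddb\vp,
\end{equation}
where $S$ is the scalar curvature and $\underline S$ is its average. Its fixed points are the constant scalar curvature K\"ahler (cscK) metrics. S.K. Donaldson predicted that, when there is no canonical metric, the flow finds an algebraic degeneration which accounts for its absence.

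\begin{conjecture}[Donaldson \cite{Do1}]\label{conj}
A global solution of the Calabi flow on $X$ behaves in one of the following ways.
\begin{enumerate}
\item It converges to a cscK metric on $X$.
\item It converges, modulo automorphisms, to an extremal metric on $X$.
\item It converges, modulo diffeomorphisms, to an extremal metric on a different complex manifold, the central fiber of a destabilizing test configuration.
\item It develops singularities as $t\to\infty$, and its limit is a scheme which is again the central fiber of a destabilizing test configuration.
\end{enumerate}
\end{conjecture}

Known convergence theorems in higher dimension restrict either the initial metric or the solution. Chen--He \cite{CH} and Chen--Sun \cite{CS} treated initial data close to a cscK structure. Li--Wang--Zheng \cite{LWZ} proved convergence to a smooth extremal metric, or to a smooth cscK degeneration, when the initial metric is joined to it through global solutions. In dimension at least three they also assumed bounded scalar curvature. Recently they obtained orbifold limits on surfaces in the controlled cone, for small initial energy \cite{LWZ2}. Sz\'ekelyhidi \cite{Sz} found symmetric solutions on ruled surfaces which collapse at infinite time.

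Global existence is not automatic: the preprint \cite{OAI} constructs a finite time singularity in the Fubini--Study class of $\mathbb{CP}^{10}$. We therefore use the \emph{weak Calabi flow} of Streets \cite{St} and Berman--Darvas--Lu \cite{BDL}. It exists for all time and agrees with the smooth flow as long as the latter exists.

In \cite[Section 4.3]{LWZ} the fourth possibility is singled out for its difficulty. It is predicted there that in the class $c_1$ the limit is a normal variety which yields a test configuration. We prove this for every K-semistable Fano manifold. Below, $f$ denotes the Ricci potential, so that $\Ric(\omega)=\omega-\ddb f$.

\begin{theorem}\label{thmA}
Suppose $X$ is a K-semistable Fano manifold of dimension $n\ge2$. Let $\vp(t)$ be the weak Calabi flow starting from any smooth K\"ahler metric in $2\pi c_1(X)$. Then there is $T<\infty$ such that $\vp(t)$ is a smooth solution of \eqref{CF} for $t\ge T$, with uniformly bounded diameter and Sobolev constant. Moreover,
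\[
\osc_X f+\sup_X|S-n|=o(t^{-1/2})\qquad\text{as }t\to\infty .
\]
\end{theorem}

By Donaldson's lower bound for the Calabi energy \cite{Do2}, this conclusion implies K-semistability. So the hypothesis cannot be weakened.

\begin{theorem}\label{thmB}
In the situation of Theorem \ref{thmA}, $(X,\omega_{\vp(t)})$ converges in the Gromov--Hausdorff topology, as $t\to\infty$, to a $\mathbb Q$-Fano variety $X_\infty$ with a weak K\"ahler--Einstein metric. On the regular part of $X_\infty$, the metrics and complex structures converge in the smooth Cheeger--Gromov topology. The variety $X_\infty$ is the central fiber of a special test configuration of $X$ with zero Futaki invariant. It is the K-polystable degeneration of $X$, and the limit does not depend on the initial metric.
\end{theorem}

If $X$ has no K\"ahler--Einstein metric, then the third or the fourth possibility of Conjecture \ref{conj} occurs, according as $X_\infty$ is smooth or singular. Both happen in dimension three; see Section \ref{sec:ex}.

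For the K\"ahler--Ricci flow, the corresponding results are Perelman's estimates \cite{SeT} and the solution of the Hamilton--Tian conjecture (see \cite{CW,CSW}). They rely on the maximum principle, which \eqref{CF} lacks. We replace it by the next two theorems, which hold on every Fano manifold. The constant in $f$ is fixed in \eqref{deff} below, and $m$ is the volume form of total mass one.

\begin{theorem}\label{thmC}
Let $\e=\frac1{n+1}$ and $W=\int_Xe^{\e f}m$. Along a smooth Calabi flow in $2\pi c_1(X)$,
\begin{equation}\label{mono}
\frac{dW}{dt}=-\e\int_X\Big\{(1+\e)\Big(|\Ric^\circ|^2+\frac1n|\nabla\nabla f+\e\nabla f\otimes\nabla f|^2\Big)+\frac{2\e}n|\nabla f|^2\Big\}e^{\e f}m,
\end{equation}
where $\Ric^\circ$ is the traceless Ricci tensor. For each $\Lambda$, the weak Calabi flow preserves the closure, in the Mabuchi distance, of the set of normalized smooth potentials with $W<\Lambda$.
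\end{theorem}

\begin{theorem}\label{thmD}
There are positive constants $\delta_2$ and $C$, depending only on $n$, with the following property. If $\omega\in2\pi c_1(X)$ satisfies
\[
N(\omega):=\osc_Xf+\sup_X|S-n|\le\delta_2,
\]
then the Calabi flow starting from $\omega$ is smooth for all time, and $N(\omega(t))\le CN(\omega)$.
\end{theorem}

It is essential that Theorem \ref{thmD} involves no bound for the curvature tensor, since the curvature is unbounded when $X_\infty$ is singular. To pass from small to arbitrary initial data, we add a small forcing term to a smooth flow and steer it onto a nearby weak flow in finite time. Theorem \ref{thmC} supplies the $C^0$ estimate needed for this. We then deform the initial metric, following Tian--Zhu \cite{TZ} and \cite{LWZ}.

The paper is organized as follows. Section 2 proves Theorems \ref{thmC} and \ref{thmD}. Section 3 proves Theorems \ref{thmA} and \ref{thmB}. Section 4 contains examples and open questions.

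\section{Estimates of the Ricci potential}

\subsection{Preliminaries}

Let $X$ be a Fano manifold of dimension $n\ge2$, with a K\"ahler form $\omega_0\in2\pi c_1(X)$. Put $m_u=\omega_u^n/\int\omega_0^n$. In a unitary frame, $\Delta y=y_{j\bar j}$ and $|\nabla y|^2=y_jy_{\bar j}$. We write $\|\cdot\|$ for the supremum norm and $\|\cdot\|_p$ for the norm of $L^p(m)$. Let $E$ be the Monge--Amp\`ere energy, so $dE_u=m_u$ and $E(0)=0$. Let $\cH$ be the set of smooth K\"ahler potentials normalized by $E=0$.

Fix a volume form $\mu$ whose Ricci form is $\omega_0$, and set
\begin{equation}\label{deff}
f_u=\log\frac{m_u}\mu+u,\qquad \sigma_u=S(\omega_u)-n=-\Delta f_u,\qquad M(u)=\int f_u\,m_u-E(u).
\end{equation}
The variation of $f$ in the direction $\xi$ is $\Delta\xi+\xi$. The functional $M$ is the K-energy, and $dM(\xi)=-\int\xi\sigma\,m$. The Calabi flow is $\dot\vp=\sigma$. It preserves $E$ and decreases $\|\sigma\|_2$.

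We use the following known results.

\medskip\noindent\textbf{(F1)} (Darvas \cite{Da}.) The completion of the space of K\"ahler potentials in the Mabuchi distance $d$ is the CAT(0) space $\mathcal E^2$. Convergence in $d$ implies convergence in $L^2(\mu)$, and convergence of $E(u)$ and $\int u\,m_u$. Also
\[
\int|u-z|^2(m_u+m_z)\le C(n)\,d(u,z)^2 .
\]

\noindent\textbf{(F2)} (\cite{St,BDL}.) The K-energy extends to a convex lower semicontinuous functional on $\mathcal E^2$. Every point is a limit of smooth potentials whose entropies and K-energies converge to its own. Let $J_\tau u$ minimize $M+d(\cdot,u)^2/2\tau$. The map $J_\tau$ is $1$-Lipschitz, and the weak Calabi flow is $\vp(t)=\lim_kJ_{t/k}^k\vp(0)$. It is a continuous contraction semigroup, it decreases $M$, and it agrees with smooth solutions. For all $z\in\mathcal E^2$ and $h>0$,
\begin{equation}\label{EVI}
d(\vp(t+h),z)^2-d(\vp(t),z)^2\le2h\big(M(z)-M(\vp(t+h))\big).
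\end{equation}

\noindent\textbf{(F3)} (\cite{Ch,Da}.) Let $u$ be a $C^4$ K\"ahler potential and $z$ a bounded $\omega_0$-psh function. The weak geodesic $\gamma$ from $u$ to $z$ has initial velocity $v=\log_uz:=\inf_{t>0}(\gamma_t-u)/t$, and
\begin{equation}\label{log}
-\|z-u\|\le v\le z-u,\qquad\int v\,m_u=E(z)-E(u),\qquad\|v\|_2=d(u,z).
\end{equation}
Along a smooth path $u_t$ we have $\frac d{dt}d(u_t,z)^2=-2\int\dot u_t\log_{u_t}z\;m_{u_t}$.

The case of bounded $z$ follows from that of smooth $z$ by decreasing approximation, under which the velocities decrease to $v$. Note that $v\in L^2$ depends continuously on $u$. Indeed, if $u_j\to u$ in $C^4$, then the $v_j$ are uniformly bounded, $\limsup v_j\le v$ pointwise, and the integrals converge by \eqref{log}.

\medskip\noindent\textbf{(F4)} (Li--Wang \cite[Theorem 2.1 and Proposition 2.3]{LW}.) For $z\in\cH$ and $\tau>0$ there is a $C^{4,\alpha}$ K\"ahler potential $u$ with $E(u)=0$ and $\tau\sigma_u=-\log_uz$. It minimizes $M+d(\cdot,z)^2/2\tau$ among $C^{4,\alpha}$ potentials. By the approximation in (F2), $u=J_\tau z$.

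\medskip\noindent\textbf{(F5)} (Chen--Cheng \cite{CC}.) If $\|u\|$, $\|f_u\|$ and $\|\sigma_u\|$ are bounded, then $u$ is bounded in $C^{3,\alpha}$ and $\omega_u\ge c\,\omega_0$ with $c>0$. By quasilinear parabolic theory, as in \cite{CH}, a solution of $\dot u=\sigma_u+b_0$ with fixed $b_0\in C^\infty(X)$ can be continued as long as these bounds hold. After any positive time they imply bounds for all derivatives.

\subsection{A monotonicity formula}

Put $h=e^{\e f}$. The first variation of $W$ is
\begin{equation}\label{dW}
dW_u(\xi)=\int\big((1+\e)\Delta h+\e h\big)\,\xi\,m .
\end{equation}
In the next proof, the Ricci term of a Bochner formula is expressed through $\Hs f$. A cancellation of this kind appears in the gradient estimate of \cite{CC}.

\begin{lemma}\label{bochner}
For $u\in\cH$, $dW_u(\sigma_u)$ equals the right side of \eqref{mono}.
\end{lemma}

\begin{proof}
Write $\langle y\rangle=\int yh\,m$, and put $q=\langle f_{j\bar k}f_{\bar j}f_k\rangle$ and $B_{jk}=f_{jk}+\e f_jf_k$. We have $hB_{jk}=(hf_j)_k$ and
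\[
B_{\bar j\bar k,k}=(\Delta f)_{\bar j}+\e f_{\bar j}\Delta f+R_{k\bar j}f_{\bar k}+\e f_{k\bar j}f_{\bar k}
=h^{-1}(h\Delta f)_{\bar j}+f_{\bar j}-(1-\e)f_{k\bar j}f_{\bar k}.
\]
Integration by parts gives
\[
\langle|B|^2\rangle=\langle(\Delta f)^2\rangle-\langle|\nabla f|^2\rangle+(1-\e)q .
\]
On a K\"ahler manifold, $\int\Delta h\,\Delta f\,m=\int h_{j\bar k}f_{k\bar j}\,m$. Since $\e/(1-\e)=1/n$, it follows that
\[
\frac1\e\int\Delta h\,\Delta f\,m=\langle|\Hs f|^2\rangle+\e q
=\Big\langle|\Hs f|^2-\frac{(\Delta f)^2}n+\frac{|B|^2+|\nabla f|^2}n\Big\rangle .
\]
Here $|\Hs f|^2-(\Delta f)^2/n=|\Ric^\circ|^2$. By \eqref{dW},
\[
dW(\sigma)=-(1+\e)\int\Delta h\,\Delta f\,m+\e^2\langle|\nabla f|^2\rangle .
\]
The lemma follows because $(1+\e)/n-\e=2\e/n$.
\end{proof}

To treat the weak flow we use geodesic convexity of $W$, in the spirit of the flow interchange method \cite{MMS}.

\begin{lemma}\label{convex}
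For $u,z\in\cH$ we have $W(z)\ge W(u)+dW_u(\log_uz)$.
\end{lemma}

\begin{proof}
For $s>0$, let $u_t$ be Chen's approximate geodesic from $u$ to $z$:
\[
c:=\ddot u-|\nabla\dot u|^2=s\,\mu/m_{u_t}=s\,e^{u_t-f}.
\]
By \cite{Ch}, it is smooth, its $C^1$ norm and complex Hessian on $X\times[0,1]$ are bounded independently of $s$, and it converges in $C^1$ to the weak geodesic as $s\to0$. In particular $0<c\le C$.

Let $\cD y=\ddot y-2\operatorname{Re}(\dot y_j\dot u_{\bar j})+y_{j\bar k}\dot u_{\bar j}\dot u_k$. Differentiating twice and integrating by parts, we get
\[
\frac{d^2}{dt^2}\int y\,m=\int(\cD y+c\,\Delta y)\,m .
\]
Locally $f=\log\det g+\Psi$, where $\Psi$ is a potential of $\omega_{u_t}$ with $\dot\Psi=\dot u$. We have $\cD\Psi=c$, and the Bochner formula gives $\cD\log\det g=\Delta c+|\nabla\nabla\dot u|^2$. Hence $\cD h\ge\e h\,\cD f\ge\e h\Delta c$. Since $\nabla c=c(\nabla u_t-\nabla f)$,
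\[
\frac{d^2W}{dt^2}\ge(1+\e)\int h\Delta c\,m
=\e(1+\e)\int hc\big(|\nabla f|^2-\operatorname{Re}(f_j(u_t)_{\bar j})\big)m
\ge-\int hc\,|\nabla u_t|^2m .
\]
Chen's bounds give $|\nabla u_t|^2m\le C\omega_0\wedge\omega_{u_t}^{n-1}\le C\mu$. Also $hc=(se^{u_t})^\e c^{1-\e}\le Cs^\e$. Thus $d^2W/dt^2\ge-Cs^\e$. Integrate twice in $t$ and let $s\to0$.
\end{proof}

Denote by $\cK(\Lambda)$ the closure of $\{u\in\cH:W(u)<\Lambda\}$ in $\mathcal E^2$.

\begin{proof}[Proof of Theorem \ref{thmC}]
Formula \eqref{mono} is Lemma \ref{bochner}. By \eqref{dW} and (F3), Lemma \ref{convex} and the inequality $dW_u(\sigma_u)\le0$ extend by approximation to $u\in C^4$. For $z\in\cH$ and $u=J_\tau z$, (F4) then gives
\[
W(z)\ge W(u)-\tau\,dW_u(\sigma_u)\ge W(u).
\]
If $W(z)<\Lambda$, smooth approximation of $u$ shows that $J_\tau z\in\cK(\Lambda)$. Since $J_\tau$ is continuous, it preserves $\cK(\Lambda)$. By (F2), so does the weak flow.
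\end{proof}

\subsection{Estimates based on a Ricci potential bound}

In the rest of this section, constants depend only on $n$. Let $p_t$ be the kernel of $e^{t\Delta}$ with respect to $m$, and let $A=1-\Delta$.

We do not have a pointwise Ricci bound, but we show that $\Ric-\omega$ is small in the Kato sense. Such integral bounds were used for time slices of the K\"ahler--Ricci flow in \cite{TQZ,ZZ}.

\begin{lemma}\label{heat}
There is $\delta_0\in(0,\frac1{2n}]$ such that, if $N=N(\omega)\le\delta_0$, the following hold for $0<t\le1$ and all smooth $y$.
\begin{enumerate}
\item[(1)] $\int|\nabla p_t(x,\cdot)|^2p_t(x,\cdot)^{-1}m\le C/t$, and
\[
|\nabla e^{t\Delta}y|^2\le(1+CN)\,e^{t\Delta}|\nabla y|^2,\qquad\|\nabla e^{t\Delta}y\|\le Ct^{-1/2}\|y\| .
\]
\item[(2)] $\big\|\int_0^te^{s\Delta}|\Hs y|^2ds\big\|\le C\big(t^{-1}\|y\|^2+t\|\Delta y\|^2\big)$.
\item[(3)] The first eigenvalue of $-\Delta$ is at least $1/4$. Also $p_t\le Ct^{-n}$ and $p_{1/2}\ge C^{-1}$. The diameter and the Sobolev constant are at most $C$, and balls of radius $r\le1$ have measure at least $C^{-1}r^{2n}$.
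\item[(4)] $\|(\zeta-A)^{-1}y\|\le C|\zeta-1|^{-1}\|y\|$ whenever $|\arg(\zeta-1)|\ge\pi/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=|\Hs f|$, so that $\Ric\ge(1-V)\omega$, and let $k(t)=\|\int_0^te^{s\Delta}V\,ds\|$. Carron \cite[Section 3]{Car} proved the following for some $\kappa=\kappa(n)\in(0,\frac14]$. If $k(T)\le\kappa$, then positive solutions of the heat equation satisfy
\begin{equation}\label{LY}
e^{-C\sqrt{k(t)}}\,\frac{|\nabla y|^2}{y^2}-\frac{\partial_ty}y\le e^{C\sqrt{k(t)}}\,\frac nt,\qquad0<t\le T .
\end{equation}
Moreover, volume doubling and Gaussian upper bounds hold up to scale $\sqrt T$, with dimensional constants. Let $T$ be the largest number in $(0,1]$ with $k(T)\le\kappa$, and suppose for now that $t\le T$.

Apply \eqref{LY} to $p_t(x,\cdot)$ and integrate against $p_t(x,\cdot)m$. This gives the first bound in (1), and hence $\int|\nabla p_t(x,\cdot)|\,m\le Ct^{-1/2}$. For a solution of the heat equation, $(\partial_t-\Delta)|\nabla y|\le\frac12(V-1)|\nabla y|$. The Feynman--Kac formula, the Cauchy--Schwarz inequality and Khasminskii's bound $e^{t(\Delta+V)}1\le(1-k(t))^{-1}$ give
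\begin{equation}\label{BE}
|\nabla e^{t\Delta}y|^2\le\frac{e^{-t}}{1-k(t)}\,e^{t\Delta}|\nabla y|^2 .
\end{equation}
The last bound in (1) follows, since
\[
e^{t\Delta}y^2-(e^{t\Delta}y)^2=2\int_0^te^{s\Delta}|\nabla e^{(t-s)\Delta}y|^2ds\ge t\,|\nabla e^{t\Delta}y|^2 .
\]
Writing $y=e^{t\Delta}y-\int_0^te^{s\Delta}\Delta y\,ds$, we obtain $\|\nabla y\|\le C(t^{-1/2}\|y\|+t^{1/2}\|\Delta y\|)$.

Next apply $\int_0^te^{s\Delta}ds$ to the Bochner inequality
\[
|\Hs y|^2\le\Delta|\nabla y|^2+V|\nabla y|^2-2\operatorname{Re}\big((\Delta y)_jy_{\bar j}\big).
\]
In the last term, move the derivative from $\Delta y$ onto $p_sy_{\bar j}$. The result is at most
\[
(1+\kappa)\|\nabla y\|^2+C\sqrt t\,\|\Delta y\|\,\|\nabla y\|+2t\|\Delta y\|^2 .
\]
This proves (2) for $t\le T$. Take $y=f-\int f\,m$. By Cauchy--Schwarz,
\[
k(T)\le\sqrt T\,(CN^2/T)^{1/2}=CN .
\]
For small $\delta_0$ this is less than $\kappa$, so $T=1$. Therefore (1) and (2) hold, and $k(t)\le CN\sqrt t$.

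By \eqref{BE}, $e^{\Delta}$ multiplies Lipschitz constants by at most $(4/3e)^{1/2}<e^{-1/4}$. This gives the eigenvalue bound. Also $\|e^\Delta y-y\|\le C\|\nabla y\|$, by the bound on $\int|\nabla p_t|\,m$. Applying both facts to a distance function, we get $\operatorname{diam}\le e^{-1/4}\operatorname{diam}+C$. The Harnack inequality obtained from \eqref{LY} now gives $C^{-1}\le p_{1/2}\le C$. Since \eqref{LY} implies $\partial_t\log p_t\ge-n/t-Ct^{-3/4}$, we have $p_t\le Ct^{-n}$. The Sobolev inequality and the volume lower bound are standard consequences.

Because the diameter is bounded, doubling and the Gaussian upper bound hold at all scales. By \cite{CCO}, they imply that $e^{z\Delta}$ is uniformly bounded on $L^\infty$ for $|\arg z|\le7\pi/16$. Taking Laplace transforms along the boundary rays gives (4).
\end{proof}

For $\theta>0$ we have $A^{-\theta}=\Gamma(\theta)^{-1}\int_0^\infty\rho^{\theta-1}e^{-\rho A}d\rho$. Thus $A^{-\theta}$ is a contraction on $L^\infty$, and (1) gives $\|\nabla y\|\le C\|A^{3/4}y\|$. Let $\mathcal C$ be the contour $\{\frac12+re^{\pm\sqrt{-1}\pi/8}:r\ge0\}$, and put $R_\zeta=(\zeta-A)^{-1}$. On $\mathcal C$, the operators $\zeta R_\zeta$ and $AR_\zeta$ are uniformly bounded on $L^\infty$.

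If the potential varies in the direction $a$, then $\dot Ay=a_{j\bar k}y_{k\bar j}$. The next lemma controls this variation without a pointwise bound on either Hessian.

\begin{lemma}\label{comm}
If $N(\omega)\le\delta_0$ and $\zeta\in\mathcal C$, then
\[
\|R_\zeta\dot AR_\zeta y\|\le C|\zeta|^{-1}\|A^{3/4}a\|\,\|Ay\| .
\]
\end{lemma}

\begin{proof}
Put $Q(a,y)=(a_jy_{k\bar j})_{\bar k}=\dot Ay+a_j(\Delta y)_{\bar j}$. We first show that
\begin{equation}\label{Q}
\|A^{-1}Q(a,y)\|\le C\|A^{3/4}a\|\,\|Ay\| .
\end{equation}
We may assume that $y$ is real and $\|Ay\|=1$. Since $A^{-1}=(1-e^{-A})^{-1}\int_0^1e^{-tA}dt$, it suffices to estimate $\int_0^1|e^{t\Delta}Q|\,dt$ at each point.

Consider first $a=e^{-\rho A}z$, with $\|z\|\le1$ and $\rho\le1$. By Lemma \ref{heat}(1), $\|\nabla a\|\le C\rho^{-1/2}$ and $\|\Delta a\|\le C\rho^{-1}$. Use Lemma \ref{heat}(2) for $a$ with $t=\rho$, and for $y$ with $t=1$. Then
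\[
\int_0^\rho e^{t\Delta}\big(|\Hs a|\,|\Hs y|\big)dt\le C\rho^{-1/2}.
\]
Integration by parts gives
\[
\int_0^\rho\big|e^{t\Delta}\big(a_j(\Delta y)_{\bar j}\big)\big|dt\le\|\Delta y\|\int_0^\rho\big(\|\Delta a\|+Ct^{-1/2}\|\nabla a\|\big)dt\le C .
\]
For $t\ge\rho$ we use the divergence form of $Q$ and the first bound of Lemma \ref{heat}(1):
\[
\int_\rho^1|e^{t\Delta}Q|\,dt\le C\|\nabla a\|\int_\rho^1t^{-1/2}\big(e^{t\Delta}|\Hs y|^2\big)^{1/2}dt\le C\rho^{-1/2}|\log\rho|^{1/2}.
\]
Thus $\|A^{-1}Q(e^{-\rho A}z,y)\|\le C\rho^{-5/8}$ for $\rho\le1$. For $\rho\ge1$ the semigroup property gives the bound $Ce^{-\rho}$. Both bounds are integrable against $\rho^{-1/4}d\rho$, so the formula for $A^{-3/4}$ proves \eqref{Q}.

Now put $y'=R_\zeta y$. Then $\|Ay'\|\le C|\zeta|^{-1}\|Ay\|$ and $\|\nabla\Delta y'\|\le C\|AR_\zeta\Delta y\|\le C\|Ay\|$. The lemma follows from
\[
\|R_\zeta\dot Ay'\|\le C\|A^{-1}Q(a,y')\|+C|\zeta|^{-1}\|\nabla a\|\,\|\nabla\Delta y'\| .\qedhere
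\]
\end{proof}

\subsection{From a Ricci potential bound to global existence}

\begin{definition}
A \emph{forced flow} is a continuous path $\psi(t)\in\cH$ which, on each of finitely many time intervals, is a smooth solution of
\[
\dot\psi=\sigma_\psi+b,\qquad b=b_0-\int b_0\,m_\psi,
\]
with $b_0\in C^\infty(X)$ fixed on that interval. We write $\beta=\sup_t\|A_tb\|$, where $A_t=1-\Delta_{\psi(t)}$.
\end{definition}

\begin{proposition}\label{forced}
There are $\delta_1>0$ and $C_1\ge1$ with the following properties. Suppose a forced flow on $[0,T)$, $T\le1$, satisfies $N_0:=N(\psi(0))\le\delta_1$ and $\beta\le\delta_1$. Then
\[
N(\psi(t))\le C_1(N_0+\beta)\le\delta_0 .
\]
The bounds of (F5) hold with constants depending only on the background data and $\psi(0)$, so the flow extends to time $T$. If $b=0$, the flow exists on $[0,1]$ and
\begin{equation}\label{decay}
N(\psi(1))\le C_1\big(\|\sigma_{\psi(0)}\|_2+N_0^2\big).
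\end{equation}
\end{proposition}

\begin{proof}
We work on the maximal initial interval where $N\le\delta_0$. Let $y_t=f_{\psi(t)}-M(\psi(0))$, and let $L(\zeta)=(\zeta-1)(\zeta-2)$. Then
\[
\dot y=-L(A)y+(2-A)b,\qquad\|A_0y_0\|\le N_0,\qquad N(\psi(t))\le4\|A_ty_t\| .
\]
Put $G_{\theta,\tau}(\zeta)=\zeta^\theta e^{-\tau L(\zeta)}$ for $0<\tau\le1$. On $\mathcal C$ we have $\operatorname{Re}L\ge c|\zeta|^2-C$. For fixed $\theta>0$, this gives
\[
\int_{\mathcal C}|G_{\theta,\tau}(\zeta)|\,\frac{|d\zeta|}{|\zeta|}\le C\tau^{-\theta/2}.
\]
By the Cauchy formula, $G_{\theta,\tau}(A)$ has norm at most $C\tau^{-\theta/2}$ on $L^\infty$. This last bound also holds for $\theta=0$, as one sees by translating $\mathcal C$ to the left by $\tau^{-1/2}$.

We freeze coefficients as in Kato--Tanabe \cite{KT}. Differentiate $G_{\theta,t-s}(A_s)y_s$ in $s$ and integrate over $[0,t]$. The terms containing $L(A_s)y_s$ cancel, leaving
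\begin{align*}
A_t^\theta y_t={}&G_{\theta,t}(A_0)y_0+\int_0^tG_{\theta,t-s}(A_s)(2-A_s)b\,ds\\
&+\frac1{2\pi\sqrt{-1}}\int_0^t\!\int_{\mathcal C}G_{\theta,t-s}(\zeta)\,R_\zeta\dot A_sR_\zeta y_s\,d\zeta\,ds .
\end{align*}
Since $\dot\psi=(A-1)y+b$, we have $\|A^{3/4}\dot\psi\|\le2\|A^{7/4}y\|+\beta$. For $\theta\in\{1,\frac74\}$, Lemma \ref{comm} gives
\begin{equation}\label{duh}
\|A_t^\theta y_t\|\le\|G_{\theta,t}(A_0)y_0\|+C\int_0^t(t-s)^{-\theta/2}\Big(\beta+\big(\|A_s^{7/4}y_s\|+\beta\big)\|A_sy_s\|\Big)ds .
\end{equation}
The first term on the right is at most $Ct^{-(\theta-1)/2}N_0$. Define
\[
Y(t)=\sup_{s\le t}\big(\|A_sy_s\|+s^{3/8}\|A_s^{7/4}y_s\|\big).
\]
Both $\int_0^t(t-s)^{-1/2}s^{-3/8}ds$ and $t^{3/8}\int_0^t(t-s)^{-7/8}s^{-3/8}ds$ are constant multiples of $t^{1/8}$. Hence
\[
Y\le C(N_0+\beta+\beta Y+Y^2).
\]
The function $Y$ is continuous and $Y(0)\le N_0$. For small $\delta_1$ it follows that $Y\le C(N_0+\beta)$, and $N$ never reaches $\delta_0$. In particular $\dot\psi$, $f$ and $\sigma$ are bounded, so (F5) applies.

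Finally let $b=0$. Factor $G_{1,1}(A_0)$ as $e^{-A_0}$ times an operator bounded on $L^2$. Since $y_0$ has mean zero, Lemma \ref{heat}(3) gives
\[
\|G_{1,1}(A_0)y_0\|\le C\|y_0\|_2\le C\|\sigma_{\psi(0)}\|_2 .
\]
Now \eqref{decay} follows from \eqref{duh} with $\theta=t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $\delta_2=\min\{\delta_1/(2C_1),\,1/(4C_1^2)\}$, and write $N(t)$ for $N(\omega(t))$. Since $\|\sigma(t)\|_2\le\|\sigma(0)\|_2\le N(0)$, induction on the integer $k$ using \eqref{decay} gives
\begin{equation}\label{iter}
N(k)\le2C_1N(0),\qquad N(k+1)\le\tfrac12N(k)+C_1\|\sigma(k)\|_2 .
\end{equation}
By Proposition \ref{forced}, the flow exists on each interval $[k,k+1]$, and there $N(t)\le C_1N(k)$.
\end{proof}

\section{Asymptotic behavior of the Calabi flow}

From now on $X$ is K-semistable. By C. Li \cite{Li}, $M$ is bounded below. We scale $\mu$ so that $\inf M=0$.

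The Ding functional is then nonnegative as well (cf. \cite{Be1}):
\begin{equation}\label{MT}
\int e^{-u}\mu\le e^{-E(u)}\qquad\text{for bounded $\omega_0$-psh }u .
\end{equation}
Indeed, for smooth $u$ put $Z=\int e^{-u}\mu$ and solve $m_z=Z^{-1}e^{-u}\mu$ by Yau's theorem. Concavity of $E$ gives
\[
0\le M(z)=-\log Z+\int(z-u)m_z-E(z)\le-\log Z-E(u).
\]
The bounded case follows by decreasing approximation.

\subsection{Estimates around almost K\"ahler--Einstein metrics}

In this subsection $\psi\in\cH$ satisfies $N(\psi)\le\delta_0$ and $M(\psi)\le1$. The symbols $\omega,m,f,\sigma,\Delta$ refer to $\psi$. Note that $|f|\le2$. For $\vp\in\mathcal E^2$ with $E(\vp)=0$, we write $w=\vp-\psi$ and $d=d(\vp,\psi)$.

\begin{lemma}\label{C0}
There are $a=a(n)>0$ and $C=C(n,\Lambda)$ such that $\|w\|\le Cd^{\,a}$ whenever $\vp\in\cK(\Lambda)$ and $d<1$.
\end{lemma}

\begin{proof}
By approximation, assume that $\vp\in\cH$ and $W(\vp)<\Lambda$. Write $m_\vp=e^Fm$. Since $f_\vp=F+f+w$,
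\begin{equation}\label{WF}
\int e^{(1+\e)F+\e w}m\le C .
\end{equation}

\emph{Step 1.} We prove an analytic form of the $\alpha$-invariant bound of Fujita--Odaka \cite{FO}. Let $y$ be $\omega$-psh with $\sup y=0$. Since $\Delta y\ge-n$, we have $y\le e^{\Delta/2}y+n/2$. The lower bound on $p_{1/2}$ therefore gives $\int y\,m\ge-C$. Let $y_k=\max(y+k,0)$. As $y_k\ge0$,
\[
E(\psi+y_k)\ge\frac1{n+1}\int y_k\,m\ge\frac{k-C}{n+1}.
\]
By \eqref{MT}, $m\{y\le-k\}\le e^2\int e^{-\psi-y_k}\mu\le Ce^{-k/(n+1)}$. Hence
\begin{equation}\label{alpha}
\int e^{-\alpha y}m\le C(n),\qquad\alpha=\frac1{n+2}.
\end{equation}

\emph{Step 2.} We remove the weight in \eqref{WF} by an envelope argument as in \cite{GL}. Let $p=1+\e/2$ and $\ell=2p/\alpha$. Let $y$ be the largest $\omega$-psh function below $\ell w$. It has bounded Laplacian \cite{Be3}. Its Monge--Amp\`ere measure is carried by the set $K=\{y=\ell w\}$ and is at most $\ell^nm_\vp$ there. So $m_\vp(K)\ge\ell^{-n}$. Since $\ell w\le\sup y$ on $K$, (F1) gives
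\[
\sup y\ge-\ell^{n+1}\int|w|\,m_\vp\ge-C .
\]
By \eqref{alpha}, $\int e^{-2pw}m\le\int e^{-\alpha y}m\le C$. H\"older's inequality and \eqref{WF} now yield $\|e^F\|_p\le C$.

\emph{Step 3.} We use Ko{\l}odziej's estimate in the form of \cite[Theorem A]{DGG}. If $m_{\psi+y}=Gm$ and $q>1$, then $\osc y$ is bounded in terms of $n$, $q$, $\|G\|_q$ and the constants in \eqref{alpha}. Since $E(\vp)=E(\psi)$, the function $w$ vanishes somewhere. Thus $\|w\|\le C$, and we may assume that $d$ is small and positive.

Let $U=\{w<-\sqrt d\}$ and $q=1+\e/4$. By (F1), $m(U)\le Cd$. So
\[
\nu:=\|e^F1_U\|_q\le Cd^{1/q-1/p}\le\tfrac12 .
\]
Suppose $U$ is nonempty. Choose $c\in[\frac12,1]$ so that $G=(2\nu)^{-1}e^F1_U+c$ has integral one. Solve $m_{\psi+y}=Gm$ with $\sup y=0$. As $\|G\|_q\le2$, we have $y\ge-C$. With $\theta=(2\nu)^{1/n}$,
\[
m_{\psi+\theta y}\ge\theta^nGm\ge m_\vp+\nu m\qquad\text{on }U .
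\]
The set $\{w<\theta y-\sqrt d\}$ lies in $U$, so by the comparison principle it has measure zero. Therefore $w\ge-\sqrt d-C\theta$, which is the required lower bound.

For the upper bound, $w\le e^{\rho\Delta}w+n\rho\le C\rho^{-n/2}d+n\rho$. Take $\rho=d^{2/(n+2)}$.
\end{proof}

\begin{lemma}\label{static}
Suppose $M(\vp)<\infty$ and $\|w\|\le\rho\le\frac14$. Let $v=\log_\psi\vp$ and $I=\int w\,(m-m_\vp)$. Then
\begin{align}
M(\vp)-M(\psi)+\int\sigma v\,m&\ge I-8\|w\|_2^2,\label{st1}\\
\|v-e^{\rho\Delta}w\|_2^2&\le2(n+2)\rho I.\label{st2}
\end{align}
\end{lemma}

\begin{proof}
Write $m_\vp=e^Fm$, and put $H=\int F\,m_\vp$ and $J=\int w\,m$. By \eqref{log}, we have $0\le w-v\le2\rho$ and $\int(w-v)m=J$. Concavity of $E$ gives $\int w\,m_\vp\le0$, so $J\le I$.

For smooth $\vp$, the definition of $M$ gives
\[
M(\vp)-M(\psi)+\int\sigma w\,m=H+\int f\,(e^F-1-\Delta w)\,m+J-I .
\]
Let $y=n(e^{F/n}-1)$. By the arithmetic--geometric mean inequality, both $\Delta w-y$ and $e^F-1-y$ are nonnegative. They have the same integral, and by Jensen's inequality it is
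\[
-\int y\,m=n\Big(1-\int e^{-(1-1/n)F}m_\vp\Big)\le(n-1)H .
\]
So the term containing $f$ is at least $-(n-1)H\osc f\ge-H/2$. Thus
\[
M(\vp)-M(\psi)+\int\sigma w\,m\ge\tfrac12H+J-I .
\]
This step did not use the bound on $\|w\|$, so it extends to our $\vp$ by the approximation in (F2). Since $\|\sigma\|\le1$, replacing $w$ by $v$ on the left costs at most $J$. The left side of \eqref{st1} is therefore at least $H/2-I$. The entropy inequality and $e^x\le1+x+x^2$ for $|x|\le1$ give
\[
-4\int w\,m_\vp\le H+\log\int e^{-4w}m\le H-4J+16\|w\|_2^2 .
\]
That is, $H\ge4I-16\|w\|_2^2$, and \eqref{st1} follows.

For \eqref{st2}, we have $\|w-v\|_2^2\le2\rho J\le2\rho I$. The spectral theorem gives $\|w-e^{\rho\Delta}w\|_2^2\le\rho\int|\nabla w|^2m\le n\rho I$.
\end{proof}

\subsection{Regularity improvement for the weak flow}

Let $\delta_3=\delta_2/(2C_1)$, and define
\[
\cG=\{\psi\in\cH:\ N(\psi)\le\delta_3,\ M(\psi)\le\tfrac12\}.
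\]

\begin{proposition}\label{epsreg}
There is $\eta=\eta(n,\Lambda)>0$ with the following property. Suppose $\vp(t)$ is a weak Calabi flow with $\vp(0)\in\cK(\Lambda)$, $M(\vp(0))<\infty$ and $d(\vp(0),\cG)<\eta$. Then $\vp(1)\in\cH$ and $N(\vp(1))\le\delta_2$.
\end{proposition}

The forcing in the proof acts on the low frequencies of $\vp-\psi$, as in the data assimilation scheme of Azouani--Olson--Titi \cite{AOT}. Here the frequency cutoff tends to infinity in finite time.

\begin{proof}
Choose $\psi(0)\in\cG$ with $d(\vp(0),\psi(0))<\eta$. Call a forced flow from $\psi(0)$ \emph{admissible} if its time interval lies in $[0,1]$ and $\beta\le\delta_3$. Along an admissible flow, Proposition \ref{forced} gives $N\le\delta_2$. Also $M\le1$, because $\frac d{dt}M=-\|\sigma\|_2^2-\int\sigma b\,m\le\frac14\beta^2$. By Theorem \ref{thmC}, $\vp(t)\in\cK(\Lambda)$. So the preceding subsection applies to the pair $\psi(t),\vp(t)$.

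Admissible flows are uniformly bounded in $C^{3,\alpha}$, have uniformly positive metrics, and are uniformly Lipschitz in $t$ with values in $C^0$. Hence they are equicontinuous with values in $C^3$.

Write $d(t)=d(\vp(t),\psi(t))$. With $\gamma=\frac12\min\{a,\frac1{n+2}\}$, set
\[
r_k=2^{-k}\eta,\qquad\rho_k=r_k^\gamma,\qquad\lambda_k=\frac1{(n+2)\rho_k},\qquad t_0=0,\quad t_{k+1}=t_k+\frac4{\lambda_k}.
\]
For small $\eta$ we have $t_k\le\frac12$ for all $k$.

\begin{claim}
For small $\eta$, an admissible flow on $[0,t_k]$ with $d(t_k)\le r_k$ extends to an admissible flow on $[0,t_{k+1}]$ with $d(t_{k+1})\le r_{k+1}$.
\end{claim}

We drop the index $k$ from $r,\rho,\lambda$. Define
\[
b^*(t)=\lambda\Big(e^{\rho\Delta_t}w_t-\int w_t\,m_{\psi(t)}\Big),\qquad w_t=\vp(t)-\psi(t).
\]
As long as the flow is admissible and $d(t)\le2r$, Lemma \ref{C0}, Lemma \ref{heat}(3) and (F1) give
\[
\|w_t\|\le Cr^a\le\rho\le\tfrac14,\qquad\|A_tb^*(t)\|\le C\rho^{-2-n/2}r\le\delta_3/2 .
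\]
The smallness of $\eta$ needed here is independent of $k$.

Partition $[t_k,t_{k+1}]$. On the subinterval with left endpoint $t'$, continue $\psi$ with $b_0=b^*(t')$. For fixed $\rho$, the functions $\Delta_t^jb^*(t)$ with $j\le2$ are uniformly bounded. By elliptic estimates, $b^*(t)$ is therefore uniformly bounded in $C^2$. It is also equicontinuous in $t$ with values in $L^2$, because $\vp(t)$ is continuous in $L^2$ and $e^{\rho\Delta}$ depends continuously on the metric in $C^1$. Hence, as the mesh tends to zero,
\[
\|A_tb(t)\|\le\delta_3/2+o(1),\qquad\|b(t)-b^*(t)\|_2=o(1),
\]
uniformly in $t$. For a fine partition, the flow thus exists and remains admissible as long as $d\le2r$.

Let $v=\log_{\psi(t)}\vp(t)$. Apply \eqref{EVI} with $z=\psi(t+h)$, and use (F3) and the lower semicontinuity of $M$. For the upper right Dini derivative we obtain
\[
\tfrac12D^+d^2\le M(\psi)-M(\vp)-\int v\,(\sigma+b)\,m\le-I+Cd^2-\int v\,b^*m+o(1),
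\]
where the second inequality uses \eqref{st1} and (F1). Since $v$ has mean zero and $\|v\|_2=d$, \eqref{st2} gives
\[
\int v\,b^*m\ge\frac\lambda2\Big(d^2-\|v-e^{\rho\Delta}w\|_2^2\Big)\ge\frac\lambda2d^2-I .
\]
The terms $I$ cancel. For small $\eta$ we have $\lambda\ge4C$, so $D^+d^2\le-\frac\lambda2d^2+o(1)$. Hence
\[
d(t)^2\le e^{-\lambda(t-t_k)/2}r^2+o(1).
\]
For a fine enough partition, $d$ never reaches $2r$. Since $e^{-2}<\frac14$, we also get $d(t_{k+1})\le r/2$. This proves the claim.

Let $\psi^k$ be the flow so constructed on $[0,t_k]$, continued to time $1$ with $b=0$. It is admissible. By the contraction property, $d(\psi^k(1),\vp(1))\le r_k$. Each $\psi^k$ solves the Calabi flow on $[\frac12,1]$, so by (F5) the potentials $\psi^k(1)$ are bounded in $C^\infty$, with uniformly positive metrics. They therefore converge smoothly to $\vp(1)$, and $N(\vp(1))\le\delta_2$.
\end{proof}

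\subsection{Convergence of the scalar curvature}

\begin{proof}[Proof of Theorem \ref{thmA}]
Consider first a flow as in Theorem \ref{thmD}. The function $\|\sigma(t)\|_2^2=-dM/dt$ is nonincreasing and integrable, so it is $o(1/t)$. By \eqref{iter}, $N(t)=o(t^{-1/2})$. Lemma \ref{heat} bounds the diameter and the Sobolev constant. It therefore suffices to find one time at which $\vp(t)$ is smooth and $N\le\delta_2$.

Since $M$ is bounded below, the normalized Ricci potential and $S-n$ tend uniformly to zero along the K\"ahler--Ricci flow \cite{PSSW}. So there is $z_0\in\cH$ with $N(z_0)\le\delta_2$. Join it to $z_1=\vp(0)$ by a smooth path $z_s\in\cH$, and fix $\Lambda>\max_sW(z_s)$. Let $\vp_s(t)\in\cK(\Lambda)$ be the weak flow from $z_s$, and let $\eta$ be as in Proposition \ref{epsreg}. By \eqref{EVI},
\[
M(\vp_s(t))\le M(z)+\frac{d(z_s,z)^2}{2t}\qquad\text{for all }z\in\cH .
\]
Hence $M(\vp_s(t))\to0$ uniformly in $s$.

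Choose a positive integer $\ell$, and then $\nu\in(0,\frac12)$, such that
\[
2^{1-\ell}C_1\delta_2\le\frac{\delta_3}2,\qquad2C_1\sqrt\nu\le\frac{\delta_3}2,\qquad2(\ell+2)\nu\le\frac{\eta^2}4 .
\]
Choose $T$ so that $M(\vp_s(T))\le\nu$ for all $s$, and $\vp_0(T)\in\cG$. The function $D(s)=d(\vp_s(T),\cG)$ is continuous by the contraction property, and $D(0)=0$.

Suppose $D(s)<\eta$. By Proposition \ref{epsreg} and Theorem \ref{thmD}, $\vp_s(t)$ is smooth for $t\ge T+1$, and $N(\vp_s(T+2))\le2C_1\delta_2$. Monotonicity of the Calabi energy gives $\|\sigma(t)\|_2^2\le\nu$ for $t\ge T+2$. By \eqref{iter},
\[
N(\vp_s(T+2+\ell))\le2^{1-\ell}C_1\delta_2+2C_1\sqrt\nu\le\delta_3 .
\]
So $\vp_s(T+2+\ell)\in\cG$. Now \eqref{EVI} with $z=\vp_s(T)$ gives $D(s)^2\le2(\ell+2)\nu\le\eta^2/4$.

Thus $D$ takes no value in $(\eta/2,\eta)$. By continuity $D(1)\le\eta/2$, and Proposition \ref{epsreg} applies to $\vp=\vp_1$ at time $T$.
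\end{proof}

\subsection{Convergence of metrics and complex structures}

We identify the limit by comparing each late time slice with a nearby slice of a K\"ahler--Ricci flow.

\begin{lemma}\label{GH}
Suppose $\omega_j,\omega_j'\in2\pi c_1(X)$ satisfy $N(\omega_j)+N(\omega_j')\to0$ and $\|\log(m_j/m_j')\|\to0$. Then the Gromov--Hausdorff distance between $(X,\omega_j)$ and $(X,\omega_j')$ tends to zero.
\end{lemma}

\begin{proof}
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\omega_j$ with respect to $\omega_j'$. Since the classes agree,
\[
\int\sum_i(\lambda_i-1-\log\lambda_i)\,m_j'=-\int\log\frac{m_j}{m_j'}\,m_j'\to0 .
\]
Hence $\lambda_n\to1$ in $L^1(m_j')$.

Fix $r>0$. By Lemma \ref{heat}(3), $(X,\omega_j)$ has an $r$-net with at most $C(r)$ points. Let $y$ be the $\omega_j$-distance from one of them. Its squared Riemannian gradient for $\omega_j'$ is at most $\lambda_n$ almost everywhere. Let $y'=e^{\rho_j\Delta_j'}y$, where $\rho_j\to0$ so slowly that $\rho_j^{-n}\|\lambda_n-1\|_1\to0$. By Lemma \ref{heat}(1) and (3), $y'$ is $(1+o(1))$-Lipschitz for $\omega_j'$. Also $\|y-y'\|_2^2\le C\rho_j$.

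So, outside a set of measure $o(1)$, we have $|y-y'|=o(1)$ for all points of the net. For pairs of points outside this set,
\[
\operatorname{dist}_{\omega_j}\le\operatorname{dist}_{\omega_j'}+2r+o(1).
\]
The same holds with the metrics exchanged. By the volume lower bound, the complement of the two exceptional sets is $o(1)$-dense for both metrics. Since $r$ is arbitrary, the lemma follows.
\end{proof}

We recall the compactness theorem of Chen--Wang \cite[Theorems 1.2, 1.3 and 1.5]{CW}. Consider normalized K\"ahler--Ricci flows in $2\pi c_1(X)$ on a time interval of length four. Assume uniform bounds for the Sobolev constant, the diameter, the scalar curvature and $\osc f$. Then the middle time slices subconverge in the Gromov--Hausdorff topology to a normal projective variety $Z$ with log terminal singularities. The convergence is smooth away from a closed set of codimension at least four, and the partial $C^0$ estimate holds.

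As in \cite{DS,CSW}, one can then choose $k$ so that orthonormal bases of $H^0(X,-kK_X)$ define embeddings whose images converge to the $\mathbb Q$-Fano variety $Z$ in the Hilbert scheme. If the limit metric is Einstein, it is a weak K\"ahler--Einstein metric. Its smooth locus is then $Z^{\rm reg}$, and the limit space is the metric completion of $Z^{\rm reg}$.

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $t_j\to\infty$.

\emph{Step 1. Existence of a limit.} Run the K\"ahler--Ricci flow $\partial_su=f_u-c_j$ from $\vp(t_j)$, where $c_j=M(\vp(t_j))$. The function $f-c_j$ solves $\partial_sy=\Delta y+y$, so
\[
\|f-c_j\|\le e^sN(\vp(t_j)).
\]
Bando's smoothing lemma \cite[Lemma 1]{PSSW} says that $\|S-n\|(s+2)\le C(n)\osc f(s)$ whenever $\osc f(s)$ is small. Thus $N\to0$ as $j\to\infty$, uniformly for $s\in[2,6]$. By Lemma \ref{heat}, the theorem of Chen--Wang applies on this interval.

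Let $u_j$ and $\omega_j'$ be the potential and metric at $s=4$. After passing to a subsequence, $(X,\omega_j')$ converges to some $Z$. The limit metric is K\"ahler--Einstein, because the Ricci potentials tend to zero. Moreover, $\|u_j-\vp(t_j)\|\to0$, and by \eqref{deff} the ratio of the volume forms tends uniformly to $1$. By Lemma \ref{GH}, $(X,\omega_{\vp(t_j)})$ also converges to $Z$.

\emph{Step 2. Smooth convergence.} Let $\chi_j\in2\pi c_1(X)$ be the rescaled Fubini--Study metrics of the embeddings. Their bisectional curvatures are uniformly bounded above. For $t\in[t_j-1,t_j]$, write $\omega=\omega_{\vp(t)}=\chi_j+\ddb y$. The partial $C^0$ estimate and $\|\vp(t)-u_j\|\to0$ allow us to take $y$ uniformly bounded.

Let $V=|\Hs f|$ and $z=A^{-1}V$, computed for $\omega$. The bound on $k(1)$ in the proof of Lemma \ref{heat} gives $0\le z\le C$, and $\Delta z=z-V$. The Chern--Lu inequality reads $\Delta\log\operatorname{tr}_\omega\chi_j\ge-V-C_2\operatorname{tr}_\omega\chi_j$. Therefore
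\[
\Delta\big(\log\operatorname{tr}_\omega\chi_j-z-(C_2+1)y\big)\ge\operatorname{tr}_\omega\chi_j-C .
\]
By the maximum principle, $\chi_j\le C\omega$.

Now work over a compact subset of $Z^{\rm reg}$, in holomorphic charts where $\chi_j$ and $\omega_j'$ converge smoothly to K\"ahler metrics. We have
\[
\log\frac{\omega^n}{(\omega_j')^n}=f_{\vp(t)}-f_{u_j}-(\vp(t)-u_j).
\]
The right side is bounded, so $\omega$ is uniformly equivalent to $\omega_j'$ there. Since $|\nabla f|\le C$, the right side is then uniformly H\"older continuous. The interior estimate of \cite{YW} bounds $\vp(t)-u_j$ in $C^{2,\alpha}$. As $\Delta f$ is bounded, $f$ is bounded in $C^{1,\alpha}$, and so $\vp(t)-u_j$ is bounded in $C^{3,\alpha}$.

Interpolation with the bound on $\dot\vp$ shows that the derivatives of order at most three are H\"older continuous in time. Interior Schauder estimates for \eqref{CF} now bound all derivatives at $t=t_j$. Hence $\vp(t_j)-u_j\to0$ smoothly over compact subsets of $Z^{\rm reg}$.

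\emph{Step 3. Uniqueness.} The variety $Z$ is K-polystable \cite{Be2}, and its automorphism group is reductive \cite{CDS}. It lies in the closure of the orbit of $X$ in the Hilbert scheme. By reductivity and \cite{Do3}, it is the central fiber of a test configuration of $X$. This configuration is special, and its Futaki invariant vanishes because $Z$ is K\"ahler--Einstein.

A K-semistable Fano variety has only one K-polystable special degeneration \cite{LWX}. The weak K\"ahler--Einstein metric on it is unique up to automorphisms \cite{BBEGZ}. So the limit depends neither on $t_j$ nor on $\vp(0)$, and the whole flow converges.
\end{proof}

\section{Further discussion}

\subsection{Examples}\label{sec:ex}

\begin{example}
Let $X$ be one of Tian's threefolds \cite{Ti} which have no K\"ahler--Einstein metric and degenerate to the Mukai--Umemura threefold. The latter is K\"ahler--Einstein (see \cite{Ar}), so $X$ is K-semistable. By Theorem \ref{thmB}, every weak Calabi flow from a smooth metric in $2\pi c_1(X)$ converges smoothly, modulo diffeomorphisms, to the Mukai--Umemura threefold. This is the third possibility of Conjecture \ref{conj}.
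\end{example}

\begin{example}
Let $X$ be the general Fano threefold in family 2.26, a blowup of the quintic del Pezzo threefold along a line. It is K-semistable, and no smooth member of its family is K-polystable \cite{Ar}. Hence $X_\infty$ is singular, and every weak Calabi flow from a smooth metric in $2\pi c_1(X)$ realizes the fourth possibility. By Theorem \ref{thmD}, a nonempty open set of these flows is smooth on all of $[0,\infty)$. Along them $S\to n$ uniformly, while $\sup_X|Rm|\to\infty$. Indeed, a sequence of times with bounded curvature would have a limit without singular points.
\end{example}

\subsection{Further study}

1. On a K-unstable Fano manifold, Theorem \ref{thmC} still holds, but $M$ is unbounded below and our argument gives no uniform estimate at infinite time. We do not determine the limit in this case.

2. Theorem \ref{thmA} confines the singular times of the weak flow to a bounded interval. It would be interesting to know whether there are only finitely many.

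3. Both Lemma \ref{bochner} and Lemma \ref{heat} use the identity $\Ric=\omega-\ddb f$. An extension of Theorem \ref{thmB} to singular cscK limits in other K\"ahler classes would require a substitute for it.

\end{document}
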